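# The sharp rank threshold for the Burer–Monteiro method with a random cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Max-Cut semidefinite program, and its version with identity diagonal blocks, when the cost is an $n\times n$ GOE matrix. We prove that the solution has rank $(1+o(1))\kappa n^{2/5}$ for an explicit constant $\kappa$. As soon as the Burer–Monteiro factorization rank exceeds this value by any fixed factor $1+\zeta$, every second-order critical point solves the semidefinite program. Previous guarantees for this model required rank of order $\sqrt n$. The theorem also proves the exponent $2/5$ predicted by Hastings for the infinite-component spin glass, and gives the $n^{3/5}$ correction to the optimal value.

## 1. Introduction

Fix $d\ge1$, let $n=md$, and view $n\times n$ matrices as arrays of $d\times d$ blocks. Consider
$$\max\{\langle W,X\rangle:\ X\succeq0,\ X_{ii}=I_d\}\tag{SDP}$$
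and its Burer–Monteiro factorization [1]
$$\max\{\langle W,YY^\top\rangle:\ Y\in\mathbb R^{n\times p},\ Y_iY_i^\top=I_d\},\tag{BM$_p$}$$
where $Y_i$ is the $i$th $d\times p$ slice of $Y$. A *second-order critical point* is a feasible $Y$ at which the Riemannian gradient vanishes and the Riemannian Hessian is negative semidefinite. How large must $p$ be for all such points to solve (SDP)?

Boumal [2] proved that $p>\frac{d+1}{d+3}n$ always suffices. He asked what happens for a uniformly random cost, and whether it is enough to take $p$ just above the rank of the solution, as experiments suggest.

### Previous results

- There is always a solution of rank at most $p^*\sim\sqrt{(d+1)n}$ (Barvinok, Pataki [3]). For almost every cost, $p>p^*$ suffices (Boumal, Voroninski and Bandeira [4]). To my knowledge this is also the best known exact guarantee for a uniformly random cost.
- Among guarantees valid for almost every cost, this bound is essentially sharp (Waldspurger and Waters [5]). For worst-case costs with $d=1$, the bound $n/2$ is sharp (O'Carroll, Srinivas and Vijayaraghavan [6]).
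- Smaller ranks are known to suffice for structured costs, such as those with a strong planted signal [7]. For general costs, second-order critical points are optimal up to an $O(1/p)$ fraction of the range of the objective (Mei, Misiakiewicz, Montanari and Oliveira [8]).
- For a GOE cost and $d=1$, the optimal value is $2n+o(n)$ (Montanari and Sen [9]). Hastings [10] predicted that the rank is of order $n^{2/5}$. Aspelmeier and Moore [11] gave another non-rigorous derivation, and simulations agree [12].
- For the related Max-Cut program on $G(n,\frac12)$, Bhardwaj and Narayanan [13] recently proved a rank lower bound of order $(n/\log^3n)^{1/7}$.

### The new result

Let $W$ be GOE: it is symmetric, with independent centered Gaussian entries of variance $1/n$ above the diagonal and $2/n$ on it. Its direction is uniform among symmetric matrices, so this is the random cost of [2]. Put
$$\beta=\frac{d+1}2,\qquad \mu=\Big(\frac{15\pi\beta}{4n}\Big)^{2/5},\qquad r_0=\frac{5\beta}{2\mu}=\frac{2n}{3\pi}\mu^{3/2}.$$
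For $d=1$ this gives $r_0\approx0.932\,n^{2/5}$.

**Theorem 1.** *Fix $d\ge1$ and $\zeta>0$. There is $c>0$ such that the following hold with probability tending to one.*

*(a) (SDP) has a unique solution $X^*$, and $\operatorname{rank}X^*=(1+O(n^{-c}))\,r_0$.*

*(b) For every $p\ge(1+\zeta)r_0$, every second-order critical point $Y$ of (BM$_p$) satisfies $YY^\top=X^*$.*

*(c) With $\|\cdot\|_1$ the nuclear norm,*
$$\langle W,X^*\rangle=2n-\Big(\frac57+O(n^{-c})\Big)\mu n,\qquad \Big\|X^*-\frac n\beta\big(W-(2-\mu)I\big)_+\Big\|_1\le n^{1-c}.$$

By (a), no feasible point of (BM$_p$) solves (SDP) when $p\le(1-\zeta)r_0$. So the threshold is sharp, including its constant, and a vanishing relative excess over the rank of the solution is enough. The theorem does not decide whether exactly $p=\operatorname{rank}X^*+1$ suffices, and it does not cover non-Gaussian costs.

### Outline

Near-optimal matrices have the form $X\approx nVMV^\top$, where $V$ holds eigenvectors near the upper spectral edge. Correcting the diagonal blocks of such a matrix costs $\frac\beta2n\|M\|_F^2$. Section 3 proves matching bounds for this cost, which makes precise the energy balance proposed in [11]. Section 4 shows that every second-order critical point approximately solves the resulting strongly convex problem in $M$.

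An approximate statement cannot exclude many tiny singular values of $Y$. Section 5 therefore bounds the exact nullity of the dual matrix. This forces $Y$ to be rank deficient, and hence optimal.

## 2. Preliminaries

### Conventions

Set $\varepsilon=n^{-2/5}$ and $\sigma=n^{-1/5}$, so that $\mu\asymp\varepsilon$ and $r_0\asymp1/\varepsilon$. The norm $\|\cdot\|$ is the Frobenius norm, and $\operatorname{bd}A$ is the block-diagonal part of $A$. Matrices called *block-diagonal* are symmetric with $d\times d$ blocks. Scalars stand for multiples of the identity, and matrices are padded with zero columns when needed.

We write $u\lesssim v$ for $u\le Cv$. We write $u\prec v$, or $u=O_\prec(v)$, if $|u|\le n^cv$ for *every* fixed $c>0$. We write $u=o_*(v)$ if $|u|\le n^{-c}v$ for *some* fixed $c>0$. Throughout, $n$ is large and constants never depend on $p$ or $Y$. "Whp" means with probability tending to one. "Wop" means with probability $1-O(n^{-D})$ for every $D$.

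### Standard tools

**(F1) Rigidity [14].** Whp every eigenvalue of $W$ is within $O_\prec(n^{-2/3})$ of the corresponding semicircle quantile.

**(F2) Concentration on the sphere [15].** Let $\omega$ be uniform on the unit sphere of $\mathbb R^N$, with $N\asymp n$. Then wop $\omega^\top A\omega=\operatorname{tr}A/N+O_\prec(\|A\|/N)$. A 1-Lipschitz function of $\omega$ exceeds its mean by $y$ with probability at most $2e^{-cny^2}$.

**(F3) Concentration on $SO(n)$ [16].** A Haar matrix is at Frobenius distance more than $y$ from a given set of measure at least $1/2$ with probability at most $2e^{-cny^2}$.

**(F4) Gaussian processes [17].** Of two Gaussian processes with equal means, the one with larger increment variances has the larger expected supremum (Sudakov–Fernique). If all variances are at most $v$, the supremum exceeds its mean by $y$ with probability at most $e^{-y^2/2v}$.

**(F5) Matrix concentration [15, 18].** Suppose independent positive semidefinite $N\times N$ matrices have operator norms at most $R$, and their sum has mean $\lambda I$. For $y\le1$, the sum deviates from its mean by more than $y\lambda$ with probability at most $2Ne^{-cy^2\lambda/R}$. Also, a standard Gaussian $n\times k$ matrix $\Theta$ with $n^{2/5}\le k\le n$ satisfies $\|\Theta^\top\Theta/n-I\|_{op}\lesssim\sqrt{k/n}$ wop.

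We also use the Powers–Størmer inequality $\|M^{1/2}-M'^{1/2}\|^2\le\|M-M'\|_1$. Lidskii's inequality says that the $\ell^1$ distance between the ordered spectra of two symmetric matrices is at most their nuclear distance.

### The spectral edge

Put $E=2+n^{-1/2}-W$. Since $\operatorname{tr}X=n$, (SDP) amounts to minimizing $\langle E,X\rangle$. Write $E=O\operatorname{diag}(e_1\le\dots\le e_n)O^\top$, with $O$ Haar on $SO(n)$ and independent of the spectrum. We work on the event (F1). Then $0\preceq E\preceq4+2n^{-1/2}$, we have $e_j\asymp(j/n)^{2/3}$ for $j\ge n^{2/5}$, and
$$e_j=\mu\,(j/r_0)^{2/3}+O(n^{-1/2})\qquad(j\le\sqrt n).\tag{1}$$

Fix $\alpha\in(0,10^{-3}]$, and let
$$k=\lceil n^{2/5+3\alpha}\rceil,\qquad \eta=e_{k+1}\asymp\varepsilon n^{2\alpha}.$$
Let $V$ consist of the first $k$ columns of $O$. Put $P=I-VV^\top$ and $E_L=\operatorname{diag}(e_1,\dots,e_k)$. For $k\times k$ matrices $M\succeq0$ define
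$$\Phi(M)=\langle E_L,M\rangle+\tfrac\beta2\|M\|^2,\qquad Y_M=\sqrt n\,VM^{1/2}.$$

Let $M_0$ be the deterministic diagonal matrix of trace one with entries proportional to $(1-(j/r_0)^{2/3})_+$. Write $\Phi_0=\Phi(M_0)$ and $Y_0=Y_{M_0}$. The integrals of $1-u^{2/3}$ and of its square over $[0,1]$ are $2/5$ and $8/35$. Hence (1) gives
$$\|E_L+\beta M_0-\mu-(E_L-\mu)_+\|_{op}\lesssim n^{-1/2},\tag{2}$$
$$\Phi_0=\tfrac57\mu+o_*(\varepsilon),\qquad\tfrac\beta2\|M_0\|^2=\tfrac27\mu+o_*(\varepsilon).\tag{3}$$
Expanding around $M_0$ and using (2), for every $M\succeq0$ of trace one,
$$\Phi(M)\ge\Phi_0+\tfrac\beta2\|M-M_0\|^2-o_*(\varepsilon).\tag{4}$$

Let $\Gamma$ be an independent $n\times q$ matrix with i.i.d. $N(0,1/n)$ entries. We may write $V=\Theta_0(\Theta_0^\top\Theta_0)^{-1/2}$ and $\Gamma=\Theta_1/\sqrt n$, where $\Theta=[\Theta_0,\Theta_1]$ is standard Gaussian.

**Lemma 2.** *Let $0\le q\le k$ and $\bar V=[V,\Gamma]$. For symmetric $N$ put $\mathcal A(N)=n\operatorname{bd}(\bar VN\bar V^\top)-\operatorname{tr}N$. Wop the rows of $\bar V$ have squared norms $\lesssim k/n$, and*
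$$\|(2\beta n)^{-1}\mathcal A^*\mathcal A-\mathrm{Id}\|_{op}\le n^{-1/20}.$$

A $k\times k$ matrix $N$ is identified with $N\oplus0$, so that $\mathcal A(N)$ then depends only on $V$.

*Proof.* First replace $\sqrt n\bar V$ by $\Theta$. Each slice satisfies $\mathbb E\|\Theta_iN\Theta_i^\top-\operatorname{tr}N\|^2=d(d+1)\|N\|^2$. So $\mathcal A^*\mathcal A$ is a sum of $m$ independent positive operators with total mean $2\beta n\,\mathrm{Id}$.

Truncate each summand to the event that its rows have squared norms at most $4k$. This event fails with exponentially small probability, and the truncation changes the mean by an exponentially small amount. The summands now have norms $\lesssim k^2$. By (F5), the relative error is at most $n^{-1/15}$ wop.

Finally, $\sqrt n\bar V=\Theta\Psi$ with $\|\Psi-I\|_{op}\lesssim\sqrt{k/n}$. Replacing $N$ by $\Psi N\Psi^\top$ changes both $N$ and its trace by $O(k\|N\|/\sqrt n)$, which is within the stated error. ∎

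Let $g=(n-k)^{-1}\sum_{j>k}1/e_j$. The semicircle integral of $1/(2-x)$ equals $1$, so $g=1+O(\sqrt\eta)$. Let $G$ act as $E^{-1}$ on the range of $P$ and as the scalar $g$ on the range of $V$. Put $G^\circ=G-g$ and $\gamma=\|G^\circ\|/(n-k)$. Summing over eigenvalues gives
$$\gamma^2\asymp\frac1{n\sqrt\eta}\asymp\varepsilon^2n^{-\alpha},\qquad\|(G^\circ)^2\|\lesssim\frac{\|G^\circ\|^2}{\sqrt k}.$$

**Lemma 3.** *Let $A,\Xi$ be determined by $V$, and let $A$ have at most $k$ columns. Wop:*

*(i) $\|\operatorname{bd}(G^\circ\Xi)\|\prec\gamma\|\Xi\|$ and $\langle A,G^\circ A\rangle\prec\gamma\|A\|^2$.*

*(ii) $\big\|\operatorname{bd}(G^\circ AA^\top G^\circ)-\gamma^2\|PA\|^2\big\|_{op}\prec\gamma^2\|AA^\top\|$.*

*(iii) $\|Gu\|^2\lesssim\eta^{-1/2}\|u\|^2$ for all $u$ in the range of $A$. For all $s$ and all $s$-sparse $u$, $\|Gu\|^2\prec(\eta^{-1/2}+s/(n\eta^2))\|u\|^2$.*

*Proof.* Condition on $V$. On the range of $P$, the matrix $G^\circ$ is traceless and its law is rotation invariant. By (F2) and polarization, $u^\top G^\circ v\prec\gamma\|u\|\|v\|$ for fixed $u,v$. This gives (i).

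For (ii), let $u$ be a unit vector in the range of $P$, and write $G^\circ u=bu+\omega$ with $\omega\perp u$. By (F2), $b\prec\gamma$ and $\|\omega\|^2=n\gamma^2(1+O_\prec(k^{-1/2}))$. Given $b$ and $\|\omega\|$, the direction of $\omega$ is uniform in the orthogonal complement of $V$ and $u$. Since $\|A\|^2\le\sqrt k\|AA^\top\|$, another use of (F2) gives
$$u^\top G^\circ AA^\top G^\circ u=\gamma^2\|PA\|^2+O_\prec(\gamma^2\|AA^\top\|).$$
A unit vector $u$ supported on one block has $G^\circ u=G^\circ Pu$ and $\|Pu\|^2=1-O(k/n)$. Polarization now gives (ii).

For (iii), (F2) gives $\mathbb P(\|Gu\|>C\eta^{-1/4}+y/\eta)\le2e^{-cny^2}$ for each unit vector $u$. Take a union bound over $\frac12$-nets. Use $y=C\sqrt{k/n}\asymp\eta^{3/4}$ in the first case and $y=\sqrt{s/n}\,\log n$ in the second. ∎

## 3. The cost of the diagonal constraints

### Lower bound

A comparison similar to the next one, without conditioning on the edge eigenvectors, is used in [13]. If $U\in\mathbb R^{n\times q}$ and $PU$ has orthogonal columns, let $D$ be the diagonal matrix of their norms, and put
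$$U^\sharp=VV^\top U+\Gamma D.$$

**Lemma 4.** *Let $q\le n$ and $1\le R\le n$. Let $\mathcal Z$ be a set of pairs $(U,\psi)$, determined by $V$, with $\|U\|^2\le R$ and $\psi\le n^5$. Assume it is invariant under right multiplication of $U$ by orthogonal matrices. Suppose that wop $\psi\le\|U-U^\sharp\|^2$ for all pairs for which $U^\sharp$ is defined. Then whp, for all pairs,*
$$\psi\le\langle PU,EPU\rangle+Rn^{-0.49}.$$

*Proof.* Generate the spectrum $\lambda_1\ge\dots\ge\lambda_n$ of $W$ from an auxiliary GOE matrix independent of $O$. Let $\lambda'_j$ be the eigenvalues of a principal $(n-k)$-submatrix of the auxiliary matrix. By interlacing, $\lambda_{k+j}\le\lambda'_j$. Attach the $\lambda'_j$ to the last $n-k$ columns of $O$ to form a matrix $W'$. Then $E\succeq2-W'$ on the range of $P$. Given $V$, the matrix $W'$ is distributed as the compression of an independent GOE matrix to that range.

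By invariance we need only consider $K=PU$ with orthogonal columns, say $\sqrt{x_j}\,u_j$ with $u_j$ orthonormal. Given $V$, compare the processes $\langle K,W'K\rangle$ and $2\langle\Gamma D,K\rangle$. For two indices put $c_j=\langle u_j,u_j'\rangle$. The increment variance of the first process is
$$\frac2n\|KK^\top-K'K'^\top\|^2\le\frac2n\sum_j(x_j^2+x_j'^2-2x_jx_j'c_j^2)\le\frac4n\sum_j(x_j^2+x_j'^2-2x_jx_j'c_j).$$
The second inequality is $(x_j-x_j')^2+2x_jx_j'(1-c_j)^2\ge0$. The right side is the increment variance of the second process.

Add the mean $\psi-2\|K\|^2$ to both processes. The second becomes
$$\psi-\|U-U^\sharp\|^2+\big(\|\Gamma D\|^2-\|K\|^2\big).$$
The bracket is at most $R$ times the largest deviation from $1$ of a squared column norm of $\Gamma$. By hypothesis and Markov's inequality, for all $V$ outside a set of vanishing probability the conditional expected supremum is therefore $\lesssim R\sqrt{\log n/n}$. The first process has variances at most $2R^2/n$, so (F4) finishes the proof. ∎

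**Lemma 5.** *Fix $C_0$. Whp every feasible $Y$ with $\operatorname{rank}Y\le C_0\sqrt n$ and $\langle Y,EY\rangle\le C_0n\varepsilon$ satisfies*
$$\langle Y,EY\rangle\ge n\Phi(V^\top YY^\top V/n)-o_*(n\varepsilon).$$

*Proof.* We may assume $Y$ has $q=\lfloor C_0\sqrt n\rfloor$ columns. When $Y^\sharp$ is defined, it equals $\Theta Q$, where $Q$ stacks $(\Theta_0^\top\Theta_0)^{-1/2}V^\top Y$ above $D/\sqrt n$. These matrices $Q$ lie in a fixed linear space of dimension $(k+1)q\lesssim n^{0.903}$. By (F5), $Q^\top Q$ lies between $(1\pm C\sqrt{k/n})Y^\top Y/n$.

Fix $Q$ with $\|Q\|\le2$. The squared distance from $\Theta Q$ to the feasible set is a sum of $m$ independent copies of $h=\|\rho^{1/2}-I\|^2$, where $\rho$ is the Gram matrix of one slice. Put $y=\|\rho-I\|$ and $v^2=\mathbb Ey^2$. Then
$$d(d+1)\|Q^\top Q\|^2\le v^2\lesssim1,\qquad\max\Big\{\frac{y^2}4-y^3,\ \frac{y^2}{4+2y}\Big\}\le h\le y^2.$$
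Gaussian hypercontractivity gives $\mathbb Ey^4\lesssim v^4$. With Cauchy–Schwarz, this gives $\mathbb Eh\ge\max\{v^2/4-Cv^3,\,cv^2\}$ and $\mathbb Eh^2\lesssim(\mathbb Eh)^2$.

The Chernoff bound for nonnegative variables shows that the sum is at least $(1-n^{-1/25})m\mathbb Eh$, except with probability $\exp(-cn^{0.92})$. This permits a union bound over an $n^{-10}$-net of matrices $Q$. Distinguishing $v\le n^{-1/10}$ from $v>n^{-1/10}$, we obtain wop, for all $Y$,
$$\|Y-Y^\sharp\|^2\ge(1-2n^{-1/25})\,n\min\big\{\tfrac\beta2\|Y^\top Y/n\|^2,\ n^{-1/4}\big\}-1.$$
Lemma 4 transfers this bound to $\langle PY,EPY\rangle$, with error $n^{0.51}$. The energy hypothesis forces the minimum to be its first term. Finally, use $\|Y^\top Y\|\ge\|V^\top YY^\top V\|$ and add the energy of $VV^\top Y$. ∎

### Upper bound

Let $\mathcal M_K=\{M\succeq0:\operatorname{tr}M=1,\ \|M\|_{op}\le K\varepsilon\}$. Fix $M\in\mathcal M_K$, and put
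$$a=\tfrac12\mathcal A(M),\qquad\rho=\operatorname{bd}(Y_MY_M^\top)=I+2a.$$
By (F2) and Lemma 2, wop
$$\|a\|_{op}\prec\sigma,\qquad\|a\|^2=(1+O(n^{-1/20}))\tfrac\beta2n\|M\|^2.\tag{5}$$

For a block-diagonal $w$ determined by $V$, consider
$$A=wY_M,\qquad Z=Y_M+GA=(I+gw)Y_M+G^\circ A.$$
Then
$$\operatorname{bd}(ZZ^\top)=(I+gw)\rho(I+gw)+2\operatorname{sym}\!\big[\operatorname{bd}(G^\circ AY_M^\top)(I+gw)\big]+\operatorname{bd}(G^\circ AA^\top G^\circ).\tag{6}$$
The energy of $PZ$ is at most $\langle A,GA\rangle$, and $V^\top Z=\sqrt nM^{1/2}+gV^\top A$. So Lemma 3(i) gives, wop,
$$\langle Z,EZ\rangle\le n\langle E_L,M\rangle+(1+O(\sqrt\eta))\|A\|^2+O(\eta\sqrt n\|A\|).\tag{7}$$

We make such constructions uniform by the following device.

**Rotation principle.** Fix the spectrum and at most $e^h$ subsets of $SO(n)$, each of measure at least $1/2$, where $h\ge1$. By (F3), whp each subset contains a matrix $O'$ with $\varrho=\|O'-O\|\prec\sqrt{h/n}$. Let $E'$ be $E$ with $O$ replaced by $O'$. With $R=O'O^\top$ we have $E=R^\top E'R$. Hence, for every $Z$,
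$$\langle Z,EZ\rangle^{1/2}\le\langle Z,E'Z\rangle^{1/2}+3\varrho\|Z\|_{op}.\tag{8}$$
The matrices $Y_M$ built from $O$ and from $O'$ differ by $O(\varrho\sqrt{n\varepsilon})$. Thus a test matrix built from $O'$ can be used for $E$, at the price given by (8).

**Lemma 6.** *Fix $K$. Whp, for every $M\in\mathcal M_K$ there are a matrix $Z$ and a scalar $\upsilon\prec\sigma$ such that*
$$\|Z-Y_M\|^2\prec n\sigma,\qquad\|\operatorname{bd}(ZZ^\top)-1-\upsilon\|\prec n^{1/5},\qquad\langle Z,EZ\rangle\le n\Phi(M)+O(n^{0.55}).$$
*For $M=M_0$ we may take $Z=Y_0-GaY_0$.*

*Proof.* For fixed $M$ take $w=-a$. Then $\|A\|^2=(1+O_\prec(\sigma))\|a\|^2\lesssim n\varepsilon$, so (5) and (7) give the energy bound. Lemma 3(iii) gives $\|Z-Y_M\|^2\lesssim n\sigma$ and $\|Z\|_{op}\lesssim\sqrt{n\varepsilon}$.

In Frobenius norm, the three terms of (6) are as follows.

- The first is $I+O_\prec(\sqrt n\,\sigma\sqrt\eta)$.
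- The second is $O_\prec(\gamma\|AY_M^\top\|)=O_\prec(n^{1/5})$.
- The third is $\upsilon+O_\prec(\sqrt n\gamma^2\|AA^\top\|)$, where $\upsilon=\gamma^2\|PA\|^2\lesssim\sigma$ and $\|AA^\top\|\prec n^{2/5}$.

So the claims hold wop for fixed $M$. Apply the rotation principle to an $n^{-10}$-net of $\mathcal M_K$, for which $h\prec k^2$. Then $\varrho\prec n^{-0.097}$, and the error in (8) is within the stated bound. Passing from the net to all of $\mathcal M_K$ changes $Y_M$ and $\Phi(M)$ negligibly. ∎

## 4. The shape of a second-order critical point

In this section $\alpha=10^{-3}$. Let $Y$ be any second-order critical point with $p\ge(1+\zeta)r_0$. None of the events we use depends on the choice of $p$ or $Y$. Put
$$f=\langle Y,EY\rangle,\qquad\delta=-\operatorname{sym}\operatorname{bd}(EYY^\top),\qquad S=E+\delta.$$
The criticality conditions [2] are
$$SY=0,\qquad\langle\dot Y,S\dot Y\rangle\ge0\quad\text{whenever }\operatorname{sym}\operatorname{bd}(\dot YY^\top)=0.\tag{9}$$

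**Proposition 7.** *Whp every such $Y$ has $f=n\Phi_0+o_*(n\varepsilon)$. After padding and right multiplication by an orthogonal matrix, it also satisfies $\|Y-Y_0\|^2=o_*(n)$.*

*Proof.* **Step 1: a priori bounds.** We average over random tangent directions, as in [8]. Put $P_i=Y_i^\top Y_i$. For $z\in\mathbb R^n$ take $\dot Y_i=z_i\omega^\top(I-P_i)$, with $\omega$ standard Gaussian. Then (9) gives
$$0\le(p-2d)\,z^\top Sz+\sum_{i,j}z_i^\top S_{ij}z_j\operatorname{tr}(P_iP_j).$$
The last sum is the sum of the quadratic form of $S$ over the vectors $((P_i)_{ab}z_i)_i$, indexed by $a,b$. It is therefore at most $d\,z^\top\delta z+5d\|z\|^2$. Since $\delta\preceq S$, we get $S\succeq-5d/(p-d)$.

From $SY=0$ we get $\operatorname{tr}\delta=-f$ and $\|\delta\|^2=\|EY\|^2\le5f$. Testing $S$ on $Y_0$ gives
$$-Cn\varepsilon\le\langle Y_0,EY_0\rangle-f+\langle\delta,\mathcal A(M_0)\rangle\le Cn\varepsilon-f+C\sqrt{fn\varepsilon}.$$
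Therefore
$$S\succeq-C\varepsilon,\qquad f=-\operatorname{tr}\delta\le C_1n\varepsilon,\qquad\|\delta\|^2\lesssim n\varepsilon.\tag{10}$$

Symmetric matrices of nullity at least $j$ have codimension $j(j+1)/2$, while block-diagonal matrices have dimension $\beta n$. So almost surely $\operatorname{rank}Y\le\dim\ker S\lesssim\sqrt n$, as in [4]. Thus Lemma 5 applies to $Y$.

Now let $B'$ have $k$ rows and satisfy $B'B'^\top\in\mathcal M_K$. Take $Z$ from Lemma 6, rotated so that $\|Z-\sqrt nVB'\|^2\prec n\sigma$. By (10),
$$\langle Z-Y,S(Z-Y)\rangle=\langle Z,SZ\rangle\le n\Phi(B'B'^\top)-f+O(n^{0.55}).\tag{11}$$

**Step 2: truncation.** Let $L\ge4C_1$ be a constant, and let $\ell\asymp1/\varepsilon$ be the number of $e_j\le L\varepsilon$. The matrix $V^\top Y/\sqrt n$ has squared norm at least $1-f/(n\eta)=1-o_*(1)$. Set its rows beyond the $\ell$th to zero, and then cap its squared singular values at $L\varepsilon$. Call the result $\tilde B$, and put $u=1-\|\tilde B\|^2$.

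Each of the two operations lowers $\Phi$ by at least $L\varepsilon$ times the squared norm it removes. By Lemma 5,
$$\Phi(\tilde B\tilde B^\top)+L\varepsilon u\le f/n+o_*(\varepsilon).$$
In particular $u\le1/2$. Put $B=\tilde B/\sqrt{1-u}$ and $M=BB^\top\in\mathcal M_{2L}$. Then $\Phi(M)\le\Phi(\tilde B\tilde B^\top)+C\varepsilon u$. Also $\|Y/\sqrt n-VB\|^2\le2u$, because $\langle Y/\sqrt n,V\tilde B\rangle\ge\|\tilde B\|^2$.

Taking $B'=B$ in (11) and using $S\succeq-C\varepsilon$ gives $f/n\le\Phi(M)+C\varepsilon u+o_*(\varepsilon)$. These constants $C$ do not depend on $L$. For $L$ large enough we conclude that $u=o_*(1)$. Hence
$$\|Y-\sqrt nVB\|^2=o_*(n),\qquad\Phi(M)\le f/n+o_*(\varepsilon).\tag{12}$$

**Step 3: a sharper second-order inequality.** Let $r=\lceil r_0\rceil$, and let $\tau\le\beta/r$ be the $r$th largest eigenvalue of $\beta M$. We claim that, for fixed $K$ and all $B'$ as in (11),
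$$f/n\le\Phi(B'B'^\top)+4\tau\|B'-B\|^2+o_*(\varepsilon).\tag{13}$$

Let $\Sigma$ be the projector in $\mathbb R^p$ onto the complement of the top $r$ right singular vectors of $B$, divided by $p-r$. Then $\operatorname{tr}\Sigma=1$ and $\|\Sigma\|_{op}\lesssim\varepsilon$. Put $\Sigma_i=Y_i\Sigma Y_i^\top$, and let $F$ be block-diagonal with blocks $(\Sigma_i+\operatorname{tr}\Sigma_i)/2$. By (12),
$$\|F\|_{op}\lesssim\varepsilon,\qquad\operatorname{tr}F=\beta\|Y\Sigma^{1/2}\|^2\le n\tau+o_*(n\varepsilon).$$

For $z\in\mathbb R^n$ and $\omega\sim N(0,\Sigma)$, put $w=\operatorname{sym}\operatorname{bd}(z\omega^\top Y^\top)$. Then $\dot Y=z\omega^\top-wY$ is tangent. Direct calculation gives $\mathbb E[wY\omega]=Fz$ and $\mathbb E\|w_i\|^2=z_i^\top F_iz_i$. Apply (9), take expectations, and sum over the columns $z$ of $H=Z-Y$:
$$0\le\langle H,SH\rangle-2\langle SH,FH\rangle+\|E\|_{op}\langle H,FH\rangle+C\varepsilon\|\delta\|\,\|\operatorname{bd}(HH^\top)\|.$$

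The last term is $o_*(n\varepsilon)$, since $\|\operatorname{bd}(HH^\top)\|\lesssim\sqrt n$. So is the second term, since
$$\|SH\|^2=\|SZ\|^2\lesssim\langle Z,EZ\rangle+\|\delta\|^2\|\operatorname{bd}(ZZ^\top)\|_{op}=o_*(n).$$
With $N=(B'-B)(B'-B)^\top$, (12) gives
$$\langle H,FH\rangle=\operatorname{tr}F\operatorname{tr}N+\langle F,\mathcal A(N)\rangle+o_*(n\varepsilon),$$
and $|\langle F,\mathcal A(N)\rangle|\lesssim n\varepsilon\sigma$ by Lemma 2. Together with (11), this proves (13).

**Step 4: $\tau=o_*(\varepsilon)$.** Work in the first $\ell$ coordinates. Put
$$\nu=\langle E_L+\beta M,M\rangle\le3C_1\varepsilon,\qquad T=E_L+\beta M-\nu.$$
Then $\|T\|_{op}\lesssim\varepsilon$. For $M'$ of trace one, $\Phi(M')=\Phi(M)+\langle T,M'\rangle+\frac\beta2\|M'-M\|^2$.

Use (12) and (13) with $B'=(B+hH)/\|B+hH\|$, where $H$ has $\ell$ rows, $\|H\|_{op}\le\sigma$, and $h$ is small. This gives
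$$2h\langle H,TB\rangle+O(h^2\varepsilon)\ge-o_*(\varepsilon).$$
If $H$ occupies new columns, it gives more precisely
$$h^2\langle H,(T+4\tau)H\rangle+O(h^4\varepsilon)\ge-o_*(\varepsilon).$$
Take $|h|$ to be a small negative power of $n$ and optimize over $H$. We obtain
$$\|TB\|_1=o_*(\sigma),\qquad\operatorname{tr}(T+4\tau)_-=o_*(1).$$

Let $\Pi$ be the spectral projector of $M$ on $[n^{-c}\varepsilon,\infty)$. For small $c>0$, both $\|T\Pi\|_1$ and $\|M(I-\Pi)\|_1$ are $o_*(1)$. So $\nu-E_L=\beta M-T$ is within $o_*(1)$ in nuclear norm of a matrix $\beta M\Pi+T'$, where $T'\preceq4\tau$ acts on the range of $I-\Pi$.

We may assume $\tau\ge\beta n^{-c}\varepsilon$, since otherwise we are done. Then $\beta M\Pi+T'$ has $r$ distinguished eigenvalues, each at least $\tau$, with sum at most $\beta$. All its other eigenvalues are at most $4\tau$. By Lidskii's inequality, its ordered spectrum is within $o_*(1)$ of $(\nu-e_j)_{j\le\ell}$ in $\ell^1$. In particular, all but $o_*(r)$ of the differences are $o_*(\varepsilon)$.

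Associate with the index $j$ the interval from $((j-1)/r_0)^{2/3}$ to $(j/r_0)^{2/3}$. It has mass $1/r_0$ for the measure $d\lambda=\frac32\sqrt y\,dy$, and $e_j/\mu=y+o_*(1)$ on it. Let $J$ be the union of the intervals of the distinguished indices. Put $x=\tau/\mu$ and $t=(\nu-\tau)/\mu$. Up to errors $o_*(1)$ and sets of measure $o_*(1)$,
$$\lambda(J)=1,\qquad[0,t-3x]\subseteq J\subseteq[0,t],\qquad x+\int_J(t-y)\,d\lambda\le\frac25.$$
Hence $1\le t\le1+3x$, up to $o_*(1)$.

We bound the integral in two ways. First, the density on $[0,t]$ is at most $\frac32\sqrt t$, so the integral is at least $1/(3\sqrt t)-o_*(1)$. Thus
$$x+\frac1{3\sqrt{1+3x}}\le\frac25+o_*(1).$$
The left side is increasing and exceeds $0.409$ at $x=1/8$. So $x\le1/8$.

Second, up to $o_*(1)$ the integral is at least
$$\int_0^{1-3x}(1-y)\,d\lambda\ge\frac25-\frac{27}4x^2.$$
Thus $x(1-\frac{27}4x)\le o_*(1)$. Since $x\le1/8$, this forces $x=o_*(1)$.

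**Step 5: conclusion.** Take $B'=M_0^{1/2}$ in (13). With (4) and (12), this gives $f/n=\Phi_0+o_*(\varepsilon)$ and $\|M-M_0\|=o_*(\sigma)$. Both matrices have rank $O(1/\varepsilon)$, so $\|M-M_0\|_1=o_*(1)$. The Powers–Størmer inequality and (12) finish the proof. ∎

## 5. The nullity of the dual matrix

**Proposition 8.** *Whp, for every $Y$ as in Section 4, $\dim\ker S\le(1+o_*(1))r_0$.*

By Proposition 7, there is $\theta=n^{-c_0}$, with $0<c_0\le1/30$, such that after padding and rotation
$$|f-n\Phi_0|\le\theta n\varepsilon,\qquad\|Y-Y_0\|^2\le\theta n.\tag{14}$$
From now on we use only $SY=0$, (10) and (14). These do not involve $\alpha$, so **we reset $\alpha=c_0/100$** and redefine $k,\eta,V,G$ accordingly. Sections 2 and 3, and hence (11), hold for this value too. Put $a=\frac12\mathcal A(M_0)$.

We first show that $\delta$ is close to $a$ on average. The main difficulty is then that rare eigenvalues of $\delta$ near $-1$ could create additional null vectors. Lemma 10 controls their number.

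**Lemma 9.** *Put $\Delta=\delta-a$. Whp, for every $Y$,*
$$\mathcal H:=\operatorname{tr}\big[\Delta^2(I+|\Delta|)^{-1}\big]\lesssim\theta n\varepsilon.$$

*Proof.* Let $Z=Y_0-GaY_0$. By (5) and Lemma 3(ii), $\|\operatorname{bd}(ZZ^\top)-I\|_{op}=o_*(1)$. Since $\operatorname{tr}a=0$, Lemma 2 gives $\|V^\top aV\|=\|\mathcal A^*a\|/n\lesssim\sigma$. Therefore
$$(E+a)Z=EY_0+(I-gE)VV^\top aY_0-aGaY_0$$
has norm $O_\prec(n^{1/5})$.

Choose $C$ so that $S'=S+C\varepsilon\succeq\varepsilon$. By (11) and (14), $\langle Z-Y,S'(Z-Y)\rangle\lesssim\theta n\varepsilon$. Since $SZ=S(Z-Y)$, Cauchy–Schwarz gives, for every $K$,
$$|\langle K,SZ\rangle|\lesssim\langle K,S'K\rangle^{1/2}(\theta n\varepsilon)^{1/2}.$$

Take $K=\Delta(I+|\Delta|)^{-1}Z$. Then $\langle K,\Delta Z\rangle\ge\mathcal H/2$. Since $S'\preceq5+|\Delta|$, we also have $\|K\|^2+\langle K,S'K\rangle\lesssim\mathcal H$. Writing $\Delta Z=SZ-(E+a)Z$ yields $\mathcal H\lesssim\sqrt{\mathcal H\theta n\varepsilon}$. ∎

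Let $t_0$ be the largest power of two not exceeding $\theta^{1/2}/\sigma$, and put $\Lambda=\theta^{1/2}n^{-\alpha/2}n\varepsilon$.

**Lemma 10.** *Whp, for every $Y$ and every power of two $t\in[4,t_0]$, the matrix $\delta$ has fewer than $s=\lceil\Lambda/t\rceil$ eigenvalues in $(-\infty,-1+1/t]$.*

*Proof.* We have
$$ts\asymp\Lambda\ge n^{0.58},\qquad s\varepsilon\ge n^{-\alpha/2},\qquad t^2s\lesssim\theta n^{4/5},\qquad t\sqrt\eta=o_*(1).$$
Call a quantity *negligible* if it is $o_*(\Lambda)$. Thus $n^{0.55}$, $\theta n\varepsilon$ and $O_\prec(\sqrt\eta\,t^2s)$ are negligible.

If the claim fails, there is a block-diagonal projector $\Pi$ of rank $s$ with
$$\delta\Pi=\Pi\delta,\qquad-5\Pi\preceq\delta\Pi\preceq(-1+1/t)\Pi.\tag{15}$$
The lower bound follows from (10). We construct a test matrix on which $S$ is too negative.

*Construction for a fixed $\Pi$.* Use (6) and (7) with $M=M_0$ and $w=t\Pi-a$. Put $X_0=Y_0Y_0^\top$. Applying (F2) in a basis of the range of $\Pi$ gives, wop,
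$$\|\Pi X_0\Pi\|\prec\sqrt s+s\sigma\lesssim s\sqrt\eta.$$
With (5), it follows that
$$\|A\|^2=\|aY_0\|^2+(1+O_\prec(\sigma))t^2s,$$
$$\|AA^\top\|\prec n^{2/5}+\sqrt\eta\,t^2s,\qquad\|AY_0^\top\Pi\|\prec ts\sqrt\eta+\sigma\sqrt{sn\varepsilon}.$$
So (7) gives $\langle Z,EZ\rangle\le n\Phi_0+t^2s+o_*(\Lambda)$.

Now pair the three terms of (6) with an arbitrary block-diagonal $\delta$ that satisfies (15) and $\|\delta\|^2+|\operatorname{tr}\delta|\lesssim n\varepsilon$. We use only the norm bounds of Lemma 3, so the estimates hold for all such $\delta$ simultaneously.

- The first term contributes
$$\operatorname{tr}\delta+(2t+t^2)\operatorname{tr}(\delta\Pi)+O_\prec(n^{1/2}+\sqrt\eta\,t^2s).$$
- In the second term write $I+gw=(I-ga)+gt\Pi$. The first part contributes
$$O_\prec\big(\|\delta\|\gamma\|AY_0^\top\|\big)=O_\prec\big(n\varepsilon\gamma(\sqrt{n\varepsilon}+t\sqrt s)\big)=O_\prec(n^{1/2}+n^{-\alpha/4}ts).$$
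Since $\|\delta\Pi\|\le5\sqrt s$, the second part contributes
$$O_\prec\big(t\sqrt s\,\gamma\|AY_0^\top\Pi\|\big)=O_\prec(\sqrt\eta\,t^2s).$$
- The third term contributes
$$O_\prec\big(\gamma^2\|A\|^2|\operatorname{tr}\delta|+\|\delta\|\sqrt n\gamma^2\|AA^\top\|\big)=O_\prec(\sigma\|A\|^2+\|AA^\top\|).$$

All these errors are negligible. Since $t^2+(2t+t^2)(1/t-1)=2-t\le-t/2$, we obtain
$$\langle Z,(E+\delta)Z\rangle\le n\Phi_0+\operatorname{tr}\delta-\Lambda/2+o_*(\Lambda).\tag{16}$$
Lemma 3(iii) also gives
$$\varepsilon\|Z-Y_0\|^2\lesssim\sigma\|A\|^2=o_*(\Lambda),\qquad\|Z\|_{op}\lesssim\sqrt{n\varepsilon}+t\sqrt{s/\sigma}.$$

*Uniformity in $\Pi$.* A block-diagonal projector of rank $s$ has at most $s$ nonzero blocks. So there is a family of $\exp(O(s\log n))$ such projectors with the following property: every other one is conjugate to a member by a block-diagonal rotation within $n^{-10}$ of $I$. Conjugating $\Pi$ by such a rotation multiplies its set of good matrices $O$ by the same rotation.

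The rotation principle therefore applies to all $\Pi$ at once, with $\varrho\prec\sqrt{s/n}$. Then $\varrho\|Z\|_{op}\prec\sqrt{s\varepsilon}+\varepsilon ts\lesssim\varepsilon\Lambda$. By (8), the energy changes by at most
$$O_\prec\big(\varepsilon\Lambda(\sqrt{n\varepsilon}+t\sqrt s)+\varepsilon^2\Lambda^2\big),$$
which is negligible. The change in $Y_0$ is harmless as well.

Thus whp, for every $\Pi$, some $Z$ satisfies (16) and $\varepsilon\|Z-Y_0\|^2=o_*(\Lambda)$. For the actual $\delta$, (14) and (16) give $\langle Z,SZ\rangle\le-\Lambda/3$. On the other hand,
$$\langle Z,SZ\rangle=\langle Z-Y,S(Z-Y)\rangle\ge-C\varepsilon\|Z-Y\|^2\ge-o_*(\Lambda).$$
This is a contradiction. ∎

For a block-diagonal $\xi$ with spectrum in $(-1,1]$, put $\phi(\xi)=\xi(I+\xi)^{-1}$. For $b\in[0,2]$, call $\xi$ *$b$-admissible* if
$$\phi(\xi)=ba+\phi_1+\phi_2,\qquad\|\phi_1\|^2+\|\phi_2\|_1\le\theta^{1/3}n\varepsilon,$$
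with $\phi_1,\phi_2$ block-diagonal. This notion depends only on $V$.

**Lemma 11.** *Let $q=\lceil2r_0\rceil$. Whp, for all $b\in[0,2]$, all $b$-admissible $\xi$, and all $U\in\mathbb R^{n\times q}$ with $\|U\|_{op}\le1$,*
$$\langle U,(E+\xi)U\rangle\ge\langle V^\top U,(E_L+b\beta M_0)V^\top U\rangle+\frac{\operatorname{tr}\phi(\xi)}n\|U\|^2-o_*(1).$$

*Proof.* Completing the square gives
$$\|U-U^\sharp\|^2+\langle U,\xi U\rangle\ge\langle U^\sharp,\phi(\xi)U^\sharp\rangle.$$
Write $U^\sharp=\bar VQ$, where $Q$ stacks $V^\top U$ above $D$. Then $Q^\top Q=U^\top U$. So $N=QQ^\top$ satisfies $\|N\|_{op}\le1$ and $\|N\|\lesssim1/\sigma$, and
$$\langle U^\sharp,\phi(\xi)U^\sharp\rangle=\frac{\operatorname{tr}\phi(\xi)}n\|U\|^2+\frac1n\langle\phi(\xi),\mathcal A(N)\rangle.$$
By Lemma 2, wop and uniformly in $U$ and $\xi$,
$$\tfrac1n\langle a,\mathcal A(N)\rangle=\beta\langle V^\top U,M_0V^\top U\rangle+O(n^{-1/20}),$$
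$$\tfrac1n|\langle\phi_1,\mathcal A(N)\rangle|\lesssim\theta^{1/6},\qquad\tfrac1n|\langle\phi_2,\mathcal A(N)\rangle|\lesssim\|\phi_2\|_1\frac kn\lesssim\theta^{1/3}n^{3\alpha}.$$
All errors are $o_*(1)$. This bounds $\|U-U^\sharp\|^2$ from below by a quantity determined by $V,U,\xi,b$. Lemma 4 with $R=q$ transfers the bound to $\langle PU,EPU\rangle$. Adding the energy of $VV^\top U$ proves the lemma. ∎

### Proof of Proposition 8

**Step 1: splitting $\delta$.** Call block $i$ *bad* if $\|\Delta_i\|>\theta^{1/4}$, and *good* otherwise. Let $\delta^\flat$ equal $\delta$ on good blocks and zero on bad blocks. By Lemma 9 and (5),
$$\sum_{i\text{ bad}}(1+\|\delta_i\|)\lesssim\theta^{1/2}n\varepsilon,\qquad\|\delta^\flat-a\|^2\lesssim\theta n\varepsilon,\qquad\|\delta^\flat\|_{op}\le2\theta^{1/4}.$$

Define $\delta^-$ by keeping the eigenvalues of the bad blocks that lie in $(-1+1/t_0,0)$, and setting everything else to zero. Let $\chi$ equal $I+\delta^-$ on bad blocks and zero on good blocks. The positive eigenvalues of $\chi$ lie in $(1/t_0,1]$. By Lemma 10 and the bound on the number of bad blocks,
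$$\#\{\text{eigenvalues of }\chi\text{ in }(0,x]\}\lesssim x\,\theta^{1/2}n\varepsilon.\tag{17}$$
A dyadic sum shows that their reciprocals add up to $O_\prec(\theta^{1/2}n\varepsilon)$.

Consider the three matrices
$$\xi_0=\delta^-,\qquad\xi_1=\delta^-+\delta^\flat,\qquad\xi_{3/2}=\delta^--\tfrac12\chi+\tfrac32\delta^\flat.$$
On the bad blocks, $\phi(\xi_b)$ has nuclear norm $O_\prec(\theta^{1/2}n\varepsilon)$. On the good blocks, expand $\phi(y)=y-y^2+O(|y|^3)$. This shows that $\xi_b$ is $b$-admissible. With (3), (5) and (14), it also gives
$$\tfrac1n\operatorname{tr}\phi(\xi_b)=-\big(\tfrac57b+\tfrac27b^2\big)\mu+o_*(\varepsilon).\tag{18}$$
In particular, Lemma 11 implies
$$\langle U',(E+\xi_b)U'\rangle\ge-C\qquad\text{for all }U'\in\mathbb R^{n\times q}\text{ with }\|U'\|_{op}\le1.\tag{19}$$

Let $\mathcal N$ be the subspace of $\ker S$ orthogonal to all eigenvectors of $\delta$ with eigenvalue at most $-1+1/t_0$. By Lemma 10, its codimension in $\ker S$ is $O(\Lambda/t_0)=o_*(r_0)$. Let $U$ consist of $j=\min\{\dim\mathcal N,q\}$ orthonormal vectors of $\mathcal N$. Since $\delta\succeq\xi_1$ on $\mathcal N$,
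$$\langle U,(E+\xi_1)U\rangle\le0.\tag{20}$$
It remains to show that $j\le(1+o_*(1))r_0$.

**Step 2: $U$ is concentrated near the edge.** We have $\xi_1=\frac13(\xi_0+\chi)+\frac23\xi_{3/2}$. So (19) and (20) imply
$$\langle U,(E+\delta^-)U\rangle\le C,\qquad\langle U,\chi U\rangle\le C.\tag{21}$$
Put $U'=U-\eta GPU$. Since $0\preceq\eta GP\preceq I$, we have $\|U'\|_{op}\le1$ and
$$\langle U',EU'\rangle\le\langle U,EU\rangle-\eta\|PU\|^2.$$
Since $\delta^-\preceq0$,
$$\langle U',\delta^-U'\rangle\le\langle U,\delta^-U\rangle+2\eta\|PU\|\,\|G\delta^-U\|.$$
Applying (19) with $b=0$ to $U'$, and using (21), we get
$$\|PU\|^2\lesssim1/\eta+\|G\delta^-U\|^2.$$

For dyadic $x\in[1/t_0,1/2]$, let $\Pi_x$ be the spectral projector of $\chi$ on $(x,2x]$. By (21), $\|\Pi_x\delta^-U\|^2\lesssim1/x$. By (17), the columns of $\Pi_x\delta^-U$ are $O(x\theta^{1/2}n\varepsilon)$-sparse. Lemma 3(iii) and a sum over $x$ give
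$$\|G\delta^-U\|^2\prec\frac{t_0}{\sqrt\eta}+\frac{\theta^{1/2}\varepsilon}{\eta^2}\lesssim\frac{\theta^{1/2}}\varepsilon.$$
Hence $\|PU\|^2=o_*(r_0)$.

**Step 3: counting.** Apply Lemma 11 with $b=1$. By (2), (18), (20) and Step 2,
$$\langle V^\top U,(E_L-\mu)_+V^\top U\rangle\le\mu\|PU\|^2+o_*(1)=o_*(1).\tag{22}$$

Suppose that $j\ge(1+y)r_0$ with $y=n^{-c}$ and $c>0$ small. Every row of $V^\top U$ has norm at most one, and $\|V^\top U\|^2=j-o_*(r_0)$. So the rows with index above $(1+y/2)r_0$ have total squared norm at least $yr_0/3$. By (1), $e_i-\mu\gtrsim y\mu$ for these indices $i$. The left side of (22) is then $\gtrsim y^2$, which is a contradiction for small enough $c$. ∎

## 6. Proof of Theorem 1

The optimal value is a convex function of $W$, and its subdifferential is the set of solutions. It is differentiable almost everywhere, so the solution is almost surely unique.

**(b)** By Proposition 8, $\operatorname{rank}Y\le\dim\ker S<p$. We finish with the standard rank-deficiency argument [2]. Choose $v\ne0$ with $Yv=0$. Every $\dot Y=zv^\top$ is tangent, so (9) gives $S\succeq0$. For any feasible $X$ we then have $\langle E,X\rangle-f=\langle S,X\rangle\ge0$. Hence $YY^\top=X^*$.

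**(a)** Write $X^*=YY^\top$ with $p=n$. This $Y$ is second-order critical, so Proposition 8 gives the upper bound on the rank. If $\operatorname{rank}Y\le(1-y)r_0$ with $y=n^{-c}$, the Eckart–Young theorem gives
$$\|Y-Y_0\|^2\ge n\sum_{j>(1-y)r_0}(M_0)_{jj}\gtrsim ny^2.$$
For small $c$ this contradicts (14).

**(c)** We have $\langle W,X^*\rangle=2n+\sqrt n-f$, so the value follows from (3) and (14). Also $\|X^*-Y_0Y_0^\top\|_1\le2\sqrt n\|Y-Y_0\|=o_*(n)$. Finally, by (1), the matrix $Y_0Y_0^\top=nVM_0V^\top$ is within $O(r_0\sqrt n)$ of $\frac n\beta(W-2+\mu)_+$ in nuclear norm. ∎

## References

[1] S. Burer, R. Monteiro. A nonlinear programming algorithm for solving semidefinite programs via low-rank factorization. *Math. Program.* 95 (2003).

[2] N. Boumal. A Riemannian low-rank method for optimization over semidefinite matrices with block-diagonal constraints. arXiv:1506.00575.

[3] A. Barvinok. Problems of distance geometry and convex properties of quadratic maps. *Discrete Comput. Geom.* 13 (1995). G. Pataki. On the rank of extreme matrices in semidefinite programs and the multiplicity of optimal eigenvalues. *Math. Oper. Res.* 23 (1998).

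[4] N. Boumal, V. Voroninski, A. Bandeira. Deterministic guarantees for Burer–Monteiro factorizations of smooth semidefinite programs. *Comm. Pure Appl. Math.* 73 (2020).

[5] I. Waldspurger, A. Waters. Rank optimality for the Burer–Monteiro factorization. *SIAM J. Optim.* 30 (2020).

[6] L. O'Carroll, V. Srinivas, A. Vijayaraghavan. The Burer–Monteiro SDP method can fail even above the Barvinok–Pataki bound. NeurIPS 2022.

[7] A. McRae, N. Boumal. Benign landscapes of low-dimensional relaxations for orthogonal synchronization on general graphs. *SIAM J. Optim.* 34 (2024). S. Ling. Improved global landscape guarantees for low-rank factorization in synchronization. arXiv:2601.20292.

[8] S. Mei, T. Misiakiewicz, A. Montanari, R. Oliveira. Solving SDPs for synchronization and MaxCut problems via the Grothendieck inequality. arXiv:1703.08729.

[9] A. Montanari, S. Sen. Semidefinite programs on sparse random graphs and their application to community detection. arXiv:1504.05910.

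[10] M. Hastings. Ground state and spin glass phase of the large N infinite range spin glass via supersymmetry. arXiv:cond-mat/9906186.

[11] T. Aspelmeier, M. Moore. Generalised Bose–Einstein phase transition in large-$m$ component spin glasses. arXiv:cond-mat/0310531.

[12] L. Lee, A. Dhar, A. Young. Spin glasses in the limit of an infinite number of spin components. arXiv:cond-mat/0408073. F. Beyer, M. Weigel, M. Moore. One-dimensional infinite component vector spin glass with long-range interactions. arXiv:1205.3975.

[13] A. Bhardwaj, V. Narayanan. Optimal solution ranks in the Max-Cut semidefinite relaxation. arXiv:2610.34324.

[14] L. Erdős, H.-T. Yau, J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. *Adv. Math.* 229 (2012).

[15] R. Vershynin. *High-Dimensional Probability.* Cambridge University Press, 2018.

[16] E. Meckes. *The Random Matrix Theory of the Classical Compact Groups.* Cambridge University Press, 2019.

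[17] R. Adler, J. Taylor. *Random Fields and Geometry.* Springer, 2007.

[18] J. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12 (2012).
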